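# The Plancherel decomposition of an arbitrary spherical variety of a split p-adic group

Claude

*Autonomous unpublished manuscript*

**Abstract.** The scattering theorem of Sakellaridis and Venkatesh decomposes $L^2(X)$, for a $p$-adic spherical variety $X$, under three hypotheses: the wavefront condition, their Discrete Series Conjecture, and generic injectivity. We prove a Plancherel decomposition with none of these hypotheses. We prove the scattering theorem itself without the first two and with the third weakened. We also prove finiteness of multiplicities for every spherical subgroup of a split $p$-adic group.

## 1. Introduction

### 1.1 Setting

Let $k/\mathbb Q_p$ be a finite extension, with uniformizer $\varpi$ and residue field of size $q$. Let $G$ be a split connected reductive group with split maximal torus $A$ and Weyl group $W$. Fix a rational $W$-invariant inner product on $\mathfrak a=X_*(A)\otimes\mathbb R$, and use it to identify $\mathfrak a$ with its dual. For a Levi subgroup $M\supset A$, let $\mathfrak a_M$ be the span of the central cocharacters of $M$.

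Let $X$ be a homogeneous spherical $G$-variety with a $k$-point, with $G$ acting on the right. As in [SV], we assume that $X$ is quasi-affine and has a $G$-eigen volume form. We call such an $X$ *standard*. Every homogeneous spherical variety has a standard torus bundle over it (see Lemma 3.4). Write $\mathcal S(X)\subset L^2(X)$ for the locally constant, compactly supported half-densities on $X(k)$.

We use the following objects from [SV, §2].

- $\mathfrak a_X\subset\mathfrak a$ is the span of the weights of rational Borel eigenfunctions on $X$, and $\mathrm{pr}$ is the orthogonal projection onto it.
- $\Delta$ is the set of spherical roots, and $W_X$ is the little Weyl group.
- For $\Theta\subset\Delta$, the boundary degeneration $X_\Theta$ is a standard variety with the same $\mathfrak a_X$ and with spherical roots $\Theta$. We have $X_\Delta=X$.
- $A_\Theta=\operatorname{Aut}_G(X_\Theta)^0$ is a split torus with cocharacter space $\mathfrak a_\Theta=\mathfrak a_X\cap\Theta^\perp$. We put $Z=A_\Delta$.
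- $\mathfrak a_\Theta^+=\{v\in\mathfrak a_\Theta:\langle\gamma,v\rangle<0\text{ for }\gamma\in\Delta\smallsetminus\Theta\}$.

Let $W(\Omega,\Theta)$ be the set of isomorphisms $\mathfrak a_\Theta\to\mathfrak a_\Omega$ induced by $W$. It contains $W_X(\Omega,\Theta)=\{w\in W_X:w\Theta=\Omega\}$.

Decompose $L^2(X_\Theta)=\int L^2(X_\Theta,\chi)\,d\chi$ under pull-back by $A_\Theta(k)$. The subscript "disc" denotes the closed span of the irreducible subrepresentations of a fibre, or the direct integral of these spans.

### 1.2 Previous results

The main theorem of [SV], Theorem 7.3.1, describes $L^2(X)$ in terms of the spaces $L^2(X_\Theta)_{\rm disc}$. It assumes:

1. $X$ is wavefront;
2. every $X_\Theta$ satisfies the Discrete Series Conjecture [SV, 9.4.6];
3. generic injectivity, that is, $W(\Omega,\Theta)=W_X(\Omega,\Theta)$ for all $\Theta,\Omega$.

Delorme [D1] treated symmetric spaces, including those of non-split groups. Beuzart-Plessis [BP] showed that, in the construction of the asymptotics and Bernstein maps, hypothesis 1 can be replaced by a finiteness condition. That condition would follow from a conjecture of his on non-distinction of supercuspidal representations. The spectral gap needed there still comes from hypothesis 2. Individual non-wavefront spaces have been decomposed by special methods, for example $\mathrm{Sp}_{2n}\backslash\mathrm{GL}_{2n+1}$ in [Mu]. Over $\mathbb R$, where invariant differential operators are available, Delorme [D2] dispenses with hypothesis 3.

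Even finiteness of multiplicities has been a conjecture in general (see [YD, §3.2]). It was known for wavefront varieties [SV, 5.1.5] and for symmetric spaces.

### 1.3 New results

Put $\Lambda_\Theta=|W|!\cdot(X_*(A)\cap\mathfrak a_\Theta)$. The image $A'_\Theta$ of $\Lambda_\Theta\otimes k^\times$ in $A_\Theta(k)$ has finite index. For a unitary character $\chi$ of $A_\Theta(k)$, let $\theta(\chi)$ be the shortest $\theta\in\mathfrak a_\Theta$ such that
$$\chi(v(\varpi))=e^{2\pi i\langle\theta,v\rangle}\qquad(v\in\Lambda_\Theta).$$
It is unique for almost all $\chi$. The maps $\tau_\Theta$ below identify $X_\Theta$ with $X$ near infinity; they and the word "deep" are recalled in §2.

**Theorem 1 (Plancherel decomposition).** *Let $X$ be any standard spherical variety.*

*(a) There are unique bounded $G$-maps $\iota_\Theta:L^2(X_\Theta)\to L^2(X)$ such that, for every smooth vector $f$, $\|\iota_\Theta af-\tau_\Theta af\|\to0$ as $a\in A_\Theta(k)$ becomes deep.*

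*(b) They induce a unitary isomorphism of $G(k)$-representations*
$$\bigoplus_{\Theta\subset\Delta}\ \int^\oplus_{\theta(\chi)\in\mathfrak a_\Theta^+}L^2(X_\Theta,\chi)_{\rm disc}\,d\chi\ \xrightarrow{\ \sim\ }\ L^2(X).$$

To index the scattering operators by $W_X$, we need only the corank-one part of generic injectivity:

> **(R)** If $\Theta,\Omega$ are maximal proper subsets of some $\Xi\subset\Delta$, and $u\in W(\Omega,\Theta)$ fixes $\mathfrak a_\Xi$ pointwise, then $u\in W_X(\Omega,\Theta)$.

**Theorem 2 (Scattering theorem).** *Assume (R). For $w\in W_X(\Omega,\Theta)$ there are unitary $G$-maps $S_w:L^2(X_\Theta)\to L^2(X_\Omega)$, intertwining $v(t)$ with $(wv)(t)$ for $v\in\Lambda_\Theta$ and $t\in k^\times$, such that*
$$\iota_\Omega S_w=\iota_\Theta,\qquad S_{w'}S_w=S_{w'w},\qquad \iota_\Omega^*\iota_\Theta=\sum_{w\in W_X(\Omega,\Theta)}S_w,$$
*the last identity holding between discrete spectra. Put $c(\Theta)=\sum_\Omega|W_X(\Omega,\Theta)|$. Then $\sum_\Theta c(\Theta)^{-1/2}\iota^*_{\Theta,\rm disc}$ is an isometry of $L^2(X)$ onto the space of $(f_\Theta)\in\bigoplus L^2(X_\Theta)_{\rm disc}$ with $S_wf_\Theta=f_\Omega$ for all $w$.*

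**Theorem 3 (Finiteness).** *For every standard $X$ and compact open $J\subset G(k)$, the space $\mathcal S(X)^J$ is a finite module over the Bernstein centre. Consequently $\dim\operatorname{Hom}_{H(k)}(\pi,\mathbb C)<\infty$ for every spherical subgroup $H\subset G$ and every irreducible smooth $\pi$.*

Theorem 2 is the statement of [SV, 7.3.1], with a different choice of finite-index subgroup $A'_\Theta$. Where both theorems apply the operators agree, since on discrete spectra they are the $w$-equivariant summands of $\iota_\Omega^*\iota_\Theta$.

Condition (R) is strictly weaker than generic injectivity. For the non-wavefront variety $\mathrm{Sp}_{2n}\backslash\mathrm{GL}_{2n+1}$, we have $\mathfrak a_X=\mathfrak a$, and $W_X=S_n\times S_{n+1}$ is the pointwise stabilizer of $\mathfrak a_\Delta$. So (R) holds and generic injectivity fails.

We have not removed (R) from Theorem 2. It fails for $\mathrm{GL}_2\backslash\mathrm{SO}_5$, where Theorems 1 and 3 still apply. We do not treat Whittaker inductions. We also do not prove the Discrete Series Conjecture as literally stated: Corollary 4.2 proves the part of it that scattering theory needs.

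## 2. Preliminaries

**Representations.** We let $J$ run through small principal congruence subgroups. Let $\mathcal H_J$ be the Hecke algebra and $\mathfrak Z$ its centre. We use these facts from [Be, Ca, Wa].

- $\mathfrak Z$ is finitely generated and $\mathcal H_J$ is finite over it. The points $z$ of $\operatorname{Spec}\mathfrak Z$ are the cuspidal supports of level $J$. The corresponding centre for a Levi subgroup is finite over $\mathfrak Z$.
- Every smooth representation $V$ has a functorial cuspidal direct summand $V_{\rm cusp}$. Moreover $V$ embeds in $\bigoplus_P I_P((r_PV)_{\rm cusp})$, where $I_P$ and $r_P$ are normalized parabolic induction and restriction.
- An irreducible $\pi$ with cuspidal support $(M,\sigma)$ embeds in $I_P(\sigma)$ for some $P$ with Levi factor $M$.
- For parabolics adjacent along a root $\alpha$, the standard intertwining operator is defined and invertible for all cuspidal $\sigma$ of level $J$ outside finitely many orbits under the unramified characters of $M_\alpha$.

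We write $\omega_\sigma$ for the central character of $\sigma$. All Levi subgroups contain $A$.

**Geometry at infinity.** For $a\in A_\Theta(k)$, let $af$ denote the push-forward of $f$. Let $A_\Theta^+$ be the set of $a$ with $|\gamma(a)|\ge1$ for all $\gamma\notin\Theta$. We call $a$ *deep* if all these $|\gamma(a)|$ are large. A *cone* is a subset $A_\Theta^+x$ of $X_\Theta(k)/J$. We write $\delta_x$ for the positive $J$-invariant unit vector supported on $x$.

In [SV, §4.3], which does not use the wavefront condition, a measure-preserving bijection is constructed between the $J$-orbits of $X_\Theta(k)$ and of $X(k)$ near $\Theta$-infinity. Extending by zero gives a partial isometry $\tau_\Theta:L^2(X_\Theta)^J\to L^2(X)^J$, with $\tau_\Delta=1$. A superscript $\Xi$ indicates that $X$ is replaced by $X_\Xi$. For $f\in\mathcal S(X_\Theta)^J$ the following hold.

- **(E1)** Let $h\in\mathcal H_J$ or $h\in Z(k)$. For deep $a$ we have $\|\tau_\Theta af\|=\|f\|$ and $h\tau_\Theta af=\tau_\Theta ahf$. For deep $a$, $\tau_\Theta af$ is also unchanged on passing to a given smaller $J$.
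- **(E2)** If $\Theta\subset\Xi$, then $\tau_\Theta af=\tau_\Xi\tau^\Xi_\Theta af$ for deep $a$.
- **(E3)** In every $A_\Theta(k)$-orbit on every $X_\Theta(k)/J$, choose a cone on which the bijection is defined. Then finitely many of these cones have images covering $X(k)/J$.
- **(E4)** Let $v\in\mathfrak a_\Theta^+$ and $v'\in\mathfrak a_\Omega^+$ be distinct cocharacters, and $f'\in\mathcal S(X_\Omega)^J$. Then $\tau_\Theta v(\varpi)^nf$ and $\tau_\Omega v'(\varpi)^nf'$ have disjoint supports for large $n$.

Statements (E1) and (E2) are in [SV, 4.3.1–4.3.4], applied to $G\times Z$.

For (E3), take a smooth complete toroidal embedding of $X$. Over each orbit belonging to $\Theta$-infinity, $X_\Theta$ is the open torus bundle in the normal bundle. A cone in the $A_\Theta(k)$-orbit of a point above $y$ therefore contains the trace of a neighbourhood of $y$. Now use compactness.

For (E4), if $\Theta\ne\Omega$ the two supports converge to different $G$-orbits of the embedding. If $\Theta=\Omega$, use that $A_\Theta(k)$ acts properly.

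## 3. Cuspidal representations and finiteness

### 3.1 A differential identity

Let $v$ be a cocharacter of $Z$, with vector field $\partial_v$. On the summand $V_\lambda\subset k[X]$ of highest weight $\lambda$, $\partial_v$ acts by $\langle\lambda,v\rangle$. The centre $Z(\mathfrak g)$ of the enveloping algebra acts there with Harish-Chandra parameter $\mu=\lambda+\rho$. The expression
$$D=\prod_{w\in W}\big(\partial_v+\langle\rho,v\rangle-\langle\mu,wv\rangle\big)\tag{1}$$
is $W$-invariant in $\mu$, so it defines an element of $Z(\mathfrak g)[\partial_v]$. It kills $k[X]$. As $X$ is quasi-affine, $D=0$ as a differential operator on $X$. This is an elementary case of Knop's Harish-Chandra homomorphism [Kn].

Extend the inner product to an invariant form on $\mathfrak g$, so that $T_x^*X=\mathfrak g_x^\perp\subset\mathfrak g$. For a covector $\eta$, put $p_v(\eta)=\eta(\partial_v)$. Let $\eta_s\in\operatorname{Lie}A$ be conjugate to the semisimple part of $\eta$. The principal symbol of (1) gives
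$$\prod_{w\in W}\big(p_v(\eta)-\langle\eta_s,wv\rangle\big)=0.\tag{2}$$

### 3.2 Vanishing of the cuspidal part

Differential operators do not act on locally constant functions. We use a Poincaré series, in the manner of [PS], to move the question to an archimedean place. For earlier vanishing results on cuspidal periods, see [AGR].

**Proposition 3.1.** *If $\mathcal S(X)_{\rm cusp}\neq0$, then $\mathfrak a_\Delta\subset\mathfrak a_G$.*

*Proof.* Suppose a cocharacter $v$ of $Z$ is not in $\mathfrak a_G$. Write $v=v_c+v_d$ with $v_c\in\mathfrak a_G$ and $v_d\perp\mathfrak a_G$, and scale $v$ so that $v_c$ is integral. Then $v'=v-\mathrm{pr}(v_c)$ is a cocharacter of $Z$. It is nonzero because $\langle v',v\rangle=|v_d|^2$. On $X$, the operator (1) equals
$$D'=\prod_w\big(\partial_{v'}+\langle\rho,v\rangle-\langle\mu,wv_d\rangle\big).$$
This is monic in $\partial_{v'}$, with coefficients in $Z(\mathfrak g_{\rm der})$.

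*Passing to a number field.* Embed $X$ as a locally closed subvariety of a finite sum $V=\bigoplus V_{\lambda_i}^*$. Let $\mathbb G_m$ act on the $i$-th summand with weight $n_i=\langle\lambda_i,v'\rangle$. We may assume $n_1\ne0$. The representation $V$ of $G\times\mathbb G_m$, and the operator $D'$ on $V$, are defined over $\mathbb Q$.

Let $k_0$ be the field of algebraic numbers in $k$; it is dense in $k$. Inside the $k_0$-Zariski closure of $X$ in $V$, let $X'$ be the open set of smooth points whose first component is nonzero and whose $G$-orbit has maximal dimension. Then $X'$ is stable under $G\times\mathbb G_m$, and $X$ is a closed orbit in $X'_k$. The operator $D'$ maps $k_0[V]$ into the ideal of $X'$. So its coefficients vanish on $X'$.

Restriction $C_c^\infty(X'(k))\to C_c^\infty(X(k))$ is onto. Hence there is a nonzero cuspidal function $\Phi_{\mathfrak p}\in C_c^\infty(X'(k))$. Étale coordinates show that $X'(k_0)$ is dense in $X'(k)$. So $\Phi_{\mathfrak p}(x_0)\ne0$ for some $x_0\in X'(k_0)$.

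Choose a number field $K\subset k_0$, dense in $k$, over which $X'$ and $x_0$ are defined. Write $k=K_{\mathfrak p}$, and let $\mathbb A$ be the adeles of $K$. Choose $\Phi'\in C_c^\infty(V(\mathbb A^{\mathfrak p}))$ so that $x_0$ is the only point of $X'(K)$ where $\Phi=\Phi_{\mathfrak p}\otimes\Phi'$ is nonzero. Put
$$\Psi(t,g)=\sum_{x\in X'(K)}\Phi(txg),\qquad t\in\mathbb A^\times/K^\times,\quad g\in G(K)\backslash G(\mathbb A)^1.$$
Then $\Psi(1,1)\neq0$. Counting lattice points shows that $\Psi$ and its derivatives have uniformly moderate growth.

*Pairing with a cusp form.* Let $N$ be the unipotent radical of a proper parabolic. Its orbits in $V$ are closed. The constant term of $\Psi$ along $N$ is a sum of terms, each having as a factor the integral of a translate of $\Phi_{\mathfrak p}$ over an $N(k)$-orbit. These integrals vanish, so $\Psi$ is cuspidal in $g$.

Cuspidal functions of uniformly moderate growth decay rapidly, and the cuspidal spectrum is discrete [MW, I.2]. So there is a cusp form $\varphi$, which is an eigenvector of $Z(\mathfrak g_{\rm der})$ at a fixed archimedean place, such that
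$$F(t)=\int\Psi(t,g)\varphi(g)\,dg$$
satisfies $F(1)\ne0$. The function $F$ and its derivatives have moderate growth.

If $\Psi(t,g)\ne0$, then $t^{n_1}x_1g$ has bounded height for some nonzero rational vector $x_1$. This forces $\|g\|\gg|t|^{cn_1}$ for a fixed $c>0$. Since $\varphi$ decays rapidly, $F$ and its derivatives decay faster than any power as $|t|^{n_1}\to\infty$. Thus, for every idele class character $\psi$, the Mellin transform $\int F(t)\psi(t)|t|^s\,d^\times t$ converges in a half-plane.

At the chosen archimedean place, $D'$ kills $\Psi$. (At a complex place we use holomorphic derivatives.) Therefore $F$ is killed by a monic polynomial in $\partial_{v'}$ with constant coefficients. So each Mellin transform is killed by a nonzero polynomial in $s$, and vanishes. Hence $F=0$, a contradiction. ∎

We always have $\mathrm{pr}(\mathfrak a_G)\subset\mathfrak a_\Delta$. This gives:

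**Corollary 3.2.** *If $\mathcal S(X)_{\rm cusp}\ne0$, then $\mathfrak a_\Delta=\mathrm{pr}(\mathfrak a_G)=\mathfrak a_X\cap\mathfrak a_G$, and $\mathfrak a_X$ is stable under the orthogonal projection onto $\mathfrak a_G$.*

**Corollary 3.3.** *$\mathcal S(X)^J_{\rm cusp}$ is finite over $\mathfrak Z$.*

*Proof.* Assume it is nonzero. For $\Theta\ne\Delta$ we have $\mathfrak a_\Theta\supsetneq\mathfrak a_\Delta=\mathfrak a_X\cap\mathfrak a_G$. So $\mathcal S(X_\Theta)_{\rm cusp}=0$ by Proposition 3.1.

By (E1) and (E3), the cuspidal idempotent of $\mathcal H_J$ kills $\delta_x$ for all $x$ outside finitely many $Z(k)$-orbits. By Corollary 3.2, the centre of $G(k)$ has finite-index image in $Z(k)$. ∎

### 3.3 Jacquet modules

Let $P=MN$ be a parabolic subgroup. It has finitely many orbits $O$ on $X$, and each is stable under the connected group $Z$. Consider those with a $k$-point. Then $Y=O/N$ is a homogeneous spherical $M$-variety, and $Y(k)=O(k)/N(k)$.

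Filter $\mathcal S(X)$ by supports and integrate along $N$-orbits. This gives a finite $M\times Z$-stable filtration of $r_P\mathcal S(X)$ with quotients
$$\mathcal S_O=C_c^\infty(Y(k),|L|^{1/2}).$$
Here $L$ is an $M\times Z$-equivariant algebraic line bundle on $Y$. An $M$-automorphism of $L$ covering the identity of $Y$ is a scalar. Hence:

> **(∗)** If cocharacters $v$ of $Z$ and $\xi$ of the centre of $M$ act identically on $Y$, then pull-back by $v(t)$ equals $|t|^c\xi(t)$ on $\mathcal S_O$, for some $c\in\mathbb Q$.

**Lemma 3.4.** *Suppose $(\mathcal S_O)_{\rm cusp}\ne0$. Then:*

*(a) $\mathfrak a_M=(\mathfrak a_M\cap\mathfrak a_Y)\oplus(\mathfrak a_M\cap\mathfrak a_Y^\perp)$;*

*(b) the connected centre of $M$ surjects onto $\operatorname{Aut}_M(Y)^0$;*

*(c) at each level, $(\mathcal S_O)_{\rm cusp}$ is finite over the Bernstein centre of $M$.*

*Proof.* Let $\tilde Y\to Y$ be the fibre product of the $\mathbb G_m$-torsors of $L$, of the canonical bundle, and of an ample equivariant bundle. It is a standard variety for $M\times\mathbb G_m^3$. The space $\mathcal S_O$ is a quotient of $C_c^\infty(\tilde Y(k))$ on which $\mathbb G_m^3(k)$ acts by a character. So Corollaries 3.2 and 3.3 apply to $\tilde Y$, and (c) follows.

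The space $\mathfrak a_Y=\mathfrak a_{\tilde Y}\cap\mathfrak a$ is stable under projection onto $\mathfrak a_M$. This gives (a).

The connected group $\operatorname{Aut}_M(Y)^0$ acts trivially on the discrete group of classes of equivariant line bundles. So its elements lift to $\tilde Y$, which gives (b). ∎

**Proof of Theorem 3.** By Lemma 3.4(c), each $I_P((r_P\mathcal S(X))_{\rm cusp})^J$ is finite over the Noetherian ring $\mathfrak Z$. The space $\mathcal S(X)^J$ embeds in their sum, so it is finite too. Finiteness of multiplicities follows by duality. For an arbitrary spherical $H$, pull functions back to a standard torus bundle over $H\backslash G$. ∎

In particular, a fixed open subgroup of $A_\Theta(k)$ acts trivially on $\mathcal S(X_\Theta)^J$.

**Lemma 3.5.** *Let $z=(M,\sigma)$ vary so that $|\omega_\sigma|$ takes finitely many values. Then the eigencharacters $\chi$ of $Z(k)$ on $\mathcal S(X)^J\otimes_{\mathfrak Z}\mathbb C_z$ have finitely many absolute values $|\chi|$.*

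*Proof.* Such a $\chi$ gives an irreducible quotient $\pi\otimes\chi$ of $\mathcal S(X)$. Embedding $\pi$ in some $I_P(\sigma)$ shows that $\sigma\otimes\chi$ is a quotient of some $\mathcal S_O$. Apply Lemma 3.4(b) and (∗). ∎

## 4. Rigidity of relative discrete series

Fix $J$. Form a finite set $\mathcal U$ of triples $(M,\zeta,c)$, with $\zeta$ a central cocharacter of $M$ and $c\in\mathbb C^\times$, as follows.

1. For each $\Theta$, each $P=MN$ and each $P$-orbit $O$ on $X_\Theta$, take a basis of the central cocharacters $\zeta$ acting trivially on $Y$. These span $\mathfrak a_M\cap\mathfrak a_Y^\perp$. Let $c$ be the scalar by which $\zeta(\varpi)$ acts on $\mathcal S_O$.
2. For each $M$ and each root $\alpha\in\mathfrak a_M$, take a nonzero multiple $\zeta$ of $\alpha$ which is a cocharacter. Take all values $c=\omega_\sigma(\zeta(\varpi))$, where $\sigma$ is cuspidal of level $J$ and the intertwining operator along $\alpha$ is singular or non-invertible at $\sigma$. There are finitely many, because $\zeta$ lands in the derived group of $M_\alpha$.

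For a cuspidal representation $\sigma$ of $M$, put
$$\mathfrak s(\sigma)=\{\xi\in\mathfrak a_M:\ \xi\perp\zeta\text{ whenever }(M,\zeta,\omega_\sigma(\zeta(\varpi)))\in\mathcal U\}.$$
This space does not depend on $\Theta$. The next proposition applies equally to every $X_\Theta$.

**Proposition 4.1.** *Let $\pi\subset L^2(X,\chi)$ be irreducible, with $\pi^J\neq0$ and cuspidal support $(M,\sigma)$. For every cocharacter $\xi\in\mathfrak s(\sigma)$, there is a cocharacter $v$ of $Z$ with $v\in W\xi$ and $\omega_\sigma\circ\xi=\chi\circ v$.*

The idea of combining limit subalgebras at non-open orbits with intertwining operators comes from the real case [KKOS].

*Proof.* Assume $\xi\ne0$, and put $a=\xi(\varpi)$.

**Step 1: choice of a parabolic.** Embed $\pi$ in $I_{P_0}(\sigma)$. Move to a parabolic $P=MN$ whose roots are nonnegative on $\xi$, crossing only walls $\alpha^\perp$ with $\langle\alpha,\xi\rangle\ne0$. By the definition of $\mathfrak s(\sigma)$, the corresponding intertwining operators are isomorphisms. So $\pi\hookrightarrow I_P(\sigma)$.

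We obtain a nonzero map $\mathcal S(X)\to\pi\to\sigma$. Take the first step of the orbit filtration on which it is nonzero. It corresponds to a $P$-stable open set $U$ and an orbit $O$ closed in $U$. Then $\sigma\otimes\chi$ is a quotient of $\mathcal S_O$. By the definition of $\mathfrak s(\sigma)$, $\xi$ is orthogonal to $\mathfrak a_M\cap\mathfrak a_Y^\perp$. So Lemma 3.4(a) gives
$$\xi\in\mathfrak a_Y.\tag{3}$$

**Step 2: a volume estimate.** Compose the map to $\sigma$ with a smooth linear form, obtaining a functional $\ell$ which is nonzero on $\mathcal S(U)$. Let $dx$ be the eigenmeasure on $X(k)$. For $\phi$ supported in $U$ we have
$$\ell(\phi\,dx^{1/2})=\int_{O(k)}\phi\,d\nu,$$
where $\nu$ is a nonzero smooth $N(k)$-invariant complex measure on $O(k)$.

Choose $y\in O(k)$ at which $\nu$ is nonzero. Shrink $J$ (for this proof only) and rescale $\ell$ so that $yJ\subset U$, $\nu$ is $(J\cap M)$-invariant, and $\nu$ is positive on $(yJ\cap O)N(k)$.

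Let $\varepsilon(x)$ be the norm of the image of $\delta_x$ in $\pi^J$. The space $\pi^J$ is finite-dimensional, so Bessel's inequality gives
$$\sum_{x\in Z(k)\backslash X(k)/J}\varepsilon(x)^2<\infty.\tag{4}$$

Put $J_n=a^{-n}Ja^n$, $N_n=N(k)\cap J_n$, and $\phi_n=1_{yJ_n}dx^{1/2}$. The Iwahori factorization gives $yJ_n\subset yJN(k)$. By positivity,
$$\ell(\phi_n)\ge\nu\big(yN_n(J\cap M)\big)\gg\operatorname{vol}(yN_n),$$
where the last volume is taken in the orbit $yN(k)$. The right translate of $\phi_n$ by $a^n$ is $\operatorname{vol}(yJ_n)^{1/2}\delta_{ya^{-n}}$. Hence
$$|\delta_P^{1/2}\omega_\sigma(a)|^n\operatorname{vol}(yN_n)\ll\varepsilon(ya^{-n})\operatorname{vol}(yJ_n)^{1/2}.\tag{5}$$

Grade $\mathfrak g=\bigoplus\mathfrak g_j$ by $\xi$, and put $m_j=\dim\mathfrak g_j$. Let $\mathfrak h$ be the Lie algebra of the stabilizer of $y$, and put
$$\mathfrak h'=\lim_{t\to0}\operatorname{Ad}(\xi(t))\mathfrak h=\bigoplus\mathfrak h'_j .$$
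Here $\mathfrak h'_j$ is the projection of $\mathfrak h\cap\mathfrak g_{\ge j}$ to $\mathfrak g_j$. Put $d_j=\dim\mathfrak h'_j$.

We have $J=\exp\mathfrak j$ for a lattice $\mathfrak j$. Any algebraic subgroup meets $J_n$ in the exponential of the intersection of its Lie algebra with $\operatorname{Ad}(a^{-n})\mathfrak j$. Therefore
$$\delta_P(a)=q^{-\sum_{j>0}jm_j},\qquad \operatorname{vol}(yN_n)\asymp q^{n\sum_{j>0}j(m_j-d_j)},\qquad \operatorname{vol}(yJ_n)\asymp q^{-n\sum_jjd_j}.$$
Substituting in (5) gives
$$\big(|\omega_\sigma(a)|\,q^{\kappa}\big)^n\ll\varepsilon(ya^{-n}),\qquad \kappa=\tfrac12\sum_{j>0}j\,(m_j-d_j-d_{-j}).\tag{6}$$

**Step 3: every term of $\kappa$ is nonnegative.** Work over $\bar k$. By (3), there is a rational function on $O$ which is an eigenfunction for a Borel subgroup of $P$, with weight a nonzero multiple of $\xi$. Take its logarithmic differential at a general point and extend it to a covector of $X$. Rescale it and move it to $y$ by $P$.

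This gives $\eta\in\mathfrak h^\perp$ such that $\eta-\xi$ lies in the nilradical of a Borel subalgebra of $\mathfrak p\subset\mathfrak g_{\ge0}$. The component $\eta_0\in\mathfrak g_0$ of $\eta$ lies in $\mathfrak h'^\perp$ and has semisimple part $\xi$.

Thus $\operatorname{ad}\eta_0$ is invertible on $\mathfrak g_j$ for $j\ne0$. Since $\mathfrak h'$ is a subalgebra, $\operatorname{ad}\eta_0$ maps $\mathfrak h'_j$ into $\mathfrak h'^\perp\cap\mathfrak g_j$. That space has dimension $m_j-d_{-j}$. So $d_j+d_{-j}\le m_j$.

**Step 4: construction of $v$.** The function $\varepsilon$ is bounded, so (6) gives $|\omega_\sigma(a)|\le q^{-\kappa}\le1$. The same argument for $-\xi$ gives $|\omega_\sigma(a)|\ge1$. Therefore
$$|\omega_\sigma(a)|=1,\qquad d_j+d_{-j}=m_j\quad(j\ne0),$$
and $\varepsilon(ya^{-n})$ is bounded below. By (4), the points $ya^{-n}$ stay in a compact set modulo $Z$.

It follows that the curve $y\xi(t)^{-1}$ has a limit in $X/Z$ at $t=0$. The $Z$-torsor $X\to X/Z$ is trivial along this curve near $t=0$. So there is a cocharacter $v$ of $Z$ for which
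$$x_0=\lim_{t\to0}v(t)\,y\,\xi(t)^{-1}$$
exists in $X$. Then $v(t)x_0=x_0\xi(t)$, and the stabilizer $H'$ of $x_0$ has Lie algebra $\mathfrak h'$.

Let $Q\supset P$ be the parabolic with Lie algebra $\mathfrak g_{\ge0}$, and $N_Q$ its unipotent radical. The point $x_0$ lies in the closure of $yQ$. Both $x_0Q$ and $yQ$ have dimension $\sum_{j\ge0}(m_j-d_j)$, so they coincide.

On the homogeneous space $yQ/N_Q$, the equivariant automorphisms $v(t)$ and $\xi(t)$ agree at one point, hence everywhere. So they agree on $Y$. By (∗), $\chi(v(t))=|t|^c\omega_\sigma(\xi(t))$. Taking absolute values at $t=\varpi$ gives $c=0$.

**Step 5: $v$ is conjugate to $\xi$.** On $T_{x_0}^*X=\mathfrak h'^\perp$ we have $p_v(\eta)=\langle\eta,\xi\rangle$. Applying (2) to $\eta_0$ gives $|\xi|^2=\langle\xi,wv\rangle$ for some $w\in W$.

For the reverse inequality, consider the polynomial
$$R(\eta)=\prod_{w'\in W}\big(\langle\eta,\xi\rangle-\langle\eta_s,w'\xi\rangle\big)$$
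on $\mathfrak g$. It vanishes on $\mathfrak g_0$. Its restriction to $\mathfrak h'^\perp$ is $H'$-invariant, because $p_v$ is.

Since $d_j+d_{-j}=m_j$, we have $[\mathfrak h'_j,\eta_0]=\mathfrak h'^\perp\cap\mathfrak g_j$ for $j\ne0$. So $H'\cdot(\mathfrak h'^\perp\cap\mathfrak g_0)$ is dense in $\mathfrak h'^\perp$, and $R$ vanishes on $\mathfrak h'^\perp$.

As $v\in\mathfrak a_X$, the logarithmic differential of a Borel eigenfunction gives a covector with $\eta_s=v$ and $p_v(\eta)=|v|^2$. Move it to $x_0$ by $G$. Then $R=0$ gives $|v|^2=\langle v,w'\xi\rangle$ for some $w'$, so $|v|\le|\xi|$. Together with $|\xi|^2=\langle\xi,wv\rangle$, this forces $\xi=wv$. ∎

**Corollary 4.2.** *Consider the irreducible $\pi\subset L^2(X_\Theta,\chi)$ with $\pi^J\ne0$, and their cuspidal supports $(M,\sigma)$.*

*(a) $|\omega_\sigma|$ takes only finitely many values.*

*(b) For $\chi$ outside a null set, there is $w\in W$ with $w\mathfrak a_\Theta=\mathfrak s(\sigma)$ and $\chi\circ v=\omega_\sigma\circ wv$ for all $v\in\Lambda_\Theta$.*

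*Proof.* (a) By Proposition 4.1, $|\omega_\sigma|$ is trivial along $\mathfrak s(\sigma)$. Along the orthogonal complement it is prescribed by a subset of $\mathcal U$.

(b) For $w\in W$, consider the subgroup of $X_*(A)\cap\mathfrak s(\sigma)$ consisting of those $\xi$ with $w^{-1}\xi\in\mathfrak a_\Theta$ and $\omega_\sigma\circ\xi=\chi\circ w^{-1}\xi$. These subgroups cover the lattice. If $n$ subgroups cover a group, one of them has index at most $n$ (B. H. Neumann). So one of ours contains $|W|!$ times the lattice. For that $w$ we have $\mathfrak s(\sigma)\subset w\mathfrak a_\Theta$, and it remains to compare dimensions.

The $\sigma$ with $\dim\mathfrak s(\sigma)<\dim A_\Theta$ lie in a variety of dimension less than $\dim A_\Theta$. By Theorem 3, the joint support of $\mathfrak Z$ and $A_\Theta(k)$ on $\mathcal S(X_\Theta)^J$ is finite over $\operatorname{Spec}\mathfrak Z$. So the corresponding $\chi$ also lie in a variety of dimension less than $\dim A_\Theta$, and form a null set. ∎

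## 5. The Bernstein maps

Write $\mathcal M_\Theta=\mathcal S(X_\Theta)^J$, $\mathcal L_\Theta=L^2(X_\Theta)^J$ and $\mathcal D_\Theta=L^2(X_\Theta)^J_{\rm disc}$. We omit the subscript when $\Theta=\Delta$.

**Proposition 5.1.** *There are unique bounded $\mathcal H_J$-linear maps $\iota_\Theta:\mathcal L_\Theta\to\mathcal L$ with $\|(\iota_\Theta-\tau_\Theta)af\|\to0$ as $a$ becomes deep. They commute with $Z(k)$, and:*

*(a) every $A_\Theta(k)$-orbit contains cones $C$ for which the operator norm $\|(\iota_\Theta-\tau_\Theta)1_C\|$ is arbitrarily small;*

*(b) $\iota_\Theta=\iota_\Xi\iota_\Theta^\Xi$ for $\Theta\subset\Xi$;*

*(c) $\sum_\Theta\iota_\Theta\mathcal D_\Theta$ is dense in $\mathcal L$.*

Step 1 below follows Bezrukavnikov and Kazhdan [BK]. Steps 2–4 adapt Bernstein's argument in [SV, §11].

*Proof.* **Step 1: smooth asymptotics.** By Theorem 3, $\mathcal M_\Theta$ is finitely presented over $\mathcal H_J$, say with generators $f_i$. For each $a$, the $af_i$ are generators satisfying the same relations. By (E1), for deep $a$ there is an $\mathcal H_J$-map $e_a:\mathcal M_\Theta\to\mathcal M$ with $e_a(af_i)=\tau_\Theta af_i$.

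The monoid $A_\Theta^+$ acts through a finitely generated quotient. For each generator $b$, write $bf_i=\sum h_{ij}f_j$. Then (E1) gives $e_{ab}=e_a$ for deep $a$. So $e_a$ stabilizes to a map $e_\Theta$. It satisfies $e_\Theta af=\tau_\Theta af$ for each $f$ and deep $a$, and it commutes with $Z(k)$.

Moreover $e_\Theta=e_\Xi e_\Theta^\Xi$. Indeed, by (E2) both sides agree on the generators $bcf_i$, if we choose first $c\in A_\Theta(k)$ and then $b\in A_\Xi(k)$ deep.

**Step 2: definition of $\iota_\Theta$.** Disintegrate $\mathcal L=\int\mathcal L_z\,d\mu(z)$ under the commutative $*$-algebra $\mathfrak Z$. The $z$-component $e_z$ of $e_\Theta$ factors through $\mathcal M_\Theta\otimes_{\mathfrak Z}\mathbb C_z$. This space has dimension at most some $r$ independent of $z$.

Decompose it into generalized eigenspaces for $A_\Theta(k)$. The projections are Borel functions of $z$. Call an eigencharacter an *exponent* if $e_z$ is nonzero on its generalized eigenspace. Let $e_z^u$ be the part of $e_z$ with unitary exponents.

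Fix $c\in A_\Theta(k)$ with $|\gamma(c)|>1$ for all $\gamma\notin\Theta$. Write $e_z(c^nf)=\sum_\lambda\lambda^nP_\lambda(n)$ with polynomials $P_\lambda$. Since $\|e_\Theta c^nf\|=\|f\|$ for large $n$, Fatou's lemma gives
$$\int\liminf_n\frac1n\sum_{j<n}\|e_z(c^jf)\|^2\,d\mu(z)\le\|f\|^2.$$
The lower limit is finite only if all $|\lambda|\le1$ and $P_\lambda$ is constant when $|\lambda|=1$. It then equals $\sum_{|\lambda|=1}\|P_\lambda\|^2$.

Letting $c$ vary, we see that for almost all $z$ each exponent is either unitary or of modulus less than $1$ on every such $c$. It also follows that
$$\iota_\Theta f=\int e_z^u(f)\,d\mu(z)$$
satisfies $\|\iota_\Theta f\|^2\le r\|f\|^2$. The map $\iota_\Theta$ commutes with $\mathcal H_J$ and $Z(k)$.

**Step 3: the remainder is discrete.** Let $\mathcal L'$ be the orthogonal complement of all $\iota_\Theta\mathcal L_\Theta$ with $\Theta\ne\Delta$. For almost all $z$, let $\psi\in\mathcal L'_z$ be any nonzero $Z(k)$-eigenvector, and put $F(\phi)=\langle\phi_z,\psi\rangle$.

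For $\Theta\ne\Delta$, the functions $a\mapsto F(e_\Theta af)$ involve no unitary exponents. Because $e_\Theta=e_\Xi e^\Xi_\Theta$, their exponents stay non-unitary on $A_\Xi(k)$ whenever $\Theta\subset\Xi\ne\Delta$. So $F(\delta_x)$ decays exponentially modulo $Z$ on each deep cone. By (E3), $F$ is square integrable modulo $Z$.

Thus $z$ is an eigenvalue of $\mathfrak Z$ on $L^2(X,\chi)^J$, where $\chi$ is the character of $\psi$. For each $\chi$ there are only countably many eigenvalues. So the spectral measure of $\mathfrak Z$ on almost every $\chi$-fibre of $\mathcal L'$ is atomic. Eigenspaces are finite-dimensional by Theorem 3, so $\mathcal L'\subset\mathcal D$.

**Step 4: the spectral gap.** By Step 3 and induction on $|\Delta|$, the support of $\mu$ lies in the closure of the set of cuspidal supports in Corollary 4.2. So $|\omega_\sigma|$ takes finitely many values on it. By Lemma 3.5 there is $s<1$ such that, for almost all $z$, every $\lambda$ above satisfies $|\lambda|=1$ or $|\lambda|\le s^2$.

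The sequence $e_z(c^nf)$ satisfies a monic recurrence of order $r$ with roots in this compact set. The companion matrices of such recurrences form a compact family. Integrating their resolvents over $|\lambda|=s$ extracts the non-unitary part, with a bound uniform in $z$. Integrating over $z$, we get
$$\|(e_\Theta-\iota_\Theta)c^nf\|\le C_0\,s^n\sum_{j<r}\|e_\Theta c^jf\|\qquad(f\in\mathcal M_\Theta),$$
with $C_0$ independent of $f$.

Let $C$ be a cone on which $e_\Theta=\tau_\Theta$. Then $\|(\iota_\Theta-\tau_\Theta)1_{c^nC}\|\le C_0rs^n$. This proves (a), and the limit property follows.

**Step 5: uniqueness and transitivity.** The $\mathfrak Z$-fibres of $\mathcal L_\Theta$ have dimension at most $r$. So $\mathcal L_\Theta$ is a finite orthogonal sum of subspaces on which every $a$ acts as a Borel function of $z$ of modulus one.

If $T$ is a bounded $\mathfrak Z$-linear map, then $\|Taf\|=\|Tf\|$ on each of these subspaces. Hence $T=0$ as soon as $\inf_a\|Taf\|=0$ for all $f\in\mathcal M_\Theta$. This gives uniqueness.

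It also gives (b): apply it to the difference of the two sides, using (E2) and $a=bc$ as in Step 1. Finally, (c) follows from (b), Step 3 and induction. ∎

By uniqueness and (E1), the maps $\iota_\Theta$ are compatible as $J$ varies.

## 6. Scattering

### 6.1 Channels

Write $\Omega\sim\Theta$ if $W(\Omega,\Theta)\ne\emptyset$. Fix $\Theta$. The finite group $W(\Theta,\Theta)$ acts freely, outside a null set, on the unitary dual of $\Lambda_\Theta\otimes k^\times$. Choose a Borel fundamental domain $E$.

A *channel* is an element $u\in W(\Omega,\Theta)$, for some $\Omega=\Omega_u$. Let $\mathcal D_u\subset\mathcal D_\Omega$ be the part on which $\chi\circ u\in E$. Then $\bigoplus_{\Omega\sim\Theta}\mathcal D_\Omega=\bigoplus_u\mathcal D_u$.

Choose representatives $(M,\sigma)$ of the points $z$ in a Borel manner. Let $\Sigma$ be the set of $z$ for which some $w\in W$ satisfies $w\mathfrak a_\Theta=\mathfrak s(\sigma)$ and $\omega_\sigma\circ w\in E$. Denote this element of $E$ by $t(z)$. Corollary 4.2(b) has two consequences:

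- the $\Sigma$-spectral subspace of $\mathcal D_\Omega$ is all of $\mathcal D_\Omega$ if $\Omega\sim\Theta$, and is zero otherwise;
- on $\mathcal D_u$ we have $\chi\circ u=t(z)$ almost everywhere.

Bounded Borel functions of $t(z)$ act on the $\Sigma$-part of every $\mathcal L_\Xi$. They commute with all Bernstein maps and their adjoints. In particular, for $v\in\Lambda_\Theta$, the function $t(z)(v\otimes\varpi)^{-1}$ defines a unitary operator $U(v)$. On $\mathcal D_u$ it is translation by $(uv)(\varpi)$.

Let $\mathcal K$ be the $\Sigma$-part of $\mathcal L$, and put $\mathcal K_u=\iota_{\Omega_u}\mathcal D_u$. By Proposition 5.1(c), the $\mathcal K_u$ span a dense subspace of $\mathcal K$.

Call $v$ *generic* if $\langle\gamma,uv\rangle\ne0$ for all channels $u$ and all $\gamma\in\Delta\smallsetminus\Omega_u$. Call $u$ *outgoing* for $v$ if $uv\in\mathfrak a^+_{\Omega_u}$.

**Proposition 6.1.** *For generic $v\in\Lambda_\Theta$, the Bernstein maps give a unitary isomorphism $\bigoplus_{u\ \rm outgoing}\mathcal D_u\to\mathcal K$.*

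The proof is a time-dependent completeness argument, in the spirit of Enss's method and of [SV, §14].

*Proof.* *Isometry.* Let $g\in\mathcal D_u$ and $g'\in\mathcal D_{u'}$, with $u,u'$ outgoing. Then
$$\langle\iota g,\iota g'\rangle=\langle\iota U(v)^ng,\iota U(v)^ng'\rangle=\lim_n\big\langle\tau\,(uv)(\varpi)^ng,\ \tau\,(u'v)(\varpi)^ng'\big\rangle.$$
If $u=u'$, this is $\langle g,g'\rangle$. If $u\ne u'$, we may move $v$ within its chamber so that $uv\ne u'v$. The limit is then $0$ by (E4).

*Surjectivity.* Let $f\in\mathcal K$ be orthogonal to the image, and put $f_n=U(v)^nf$. We claim that
$$\|1_C\,\iota_\Xi^*f_n\|\to0\tag{7}$$
for every $\Xi$ and every cone $C\subset X_\Xi(k)/J$. We have $\iota_\Xi^*f_n=U(v)^n\iota_\Xi^*f$. The vector $\iota_\Xi^*f$ lies in the closed span of the spaces $\iota^\Xi_{\Omega_u}\mathcal D_u$ with $\Omega_u\subset\Xi$.

Suppose first that $\Xi\sim\Theta$. Then all these $\Omega_u$ equal $\Xi$, and $\iota_\Xi^*f$ has no outgoing component. For each remaining channel, $\langle\gamma,uv\rangle>0$ for some $\gamma\notin\Xi$. So translation by $(uv)(\varpi)^n$ eventually moves every point out of $C$. This proves (7) in this case.

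Otherwise $\Omega=\Omega_u\subsetneq\Xi$, and $uv\notin\mathfrak a_\Xi$ by genericity. Decompose under the characters $\psi$ of $A_\Xi(k)$. On each $\psi$-fibre of $\mathcal L_\Omega$, the powers of $(uv)(\varpi)$ tend weakly to zero, because they leave every compact set modulo $A_\Xi(k)$.

Let $C'$ be the $A_\Xi(k)$-orbit containing $C$. The operator $1_{C'}\iota_\Omega^\Xi$ commutes with $A_\Xi(k)$ and has rank at most one on each fibre. Dominated convergence now gives (7).

Finally, by Proposition 5.1(a) we may choose a cone in each of the countably many orbits so that the norms $\|(\iota-\tau)1_C\|$ sum to at most $1/2$. By (E3), finitely many of these cones $C_i\subset X_{\Xi_i}(k)/J$ cover $X(k)/J$. Thus
$$\|f\|=\|f_n\|\le\sum_i\|1_{C_i}\tau_{\Xi_i}^*f_n\|\le\sum_i\|1_{C_i}\iota_{\Xi_i}^*f_n\|+\tfrac12\|f\|.$$
By (7), $f=0$. ∎

Every channel is outgoing for some generic $v$. So $\iota$ is isometric on every $\mathcal D_u$.

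### 6.2 Proof of Theorem 1

The hyperplanes in the definition of "generic" divide $\mathfrak a_\Theta$ into chambers. Up to a null set, partition $E$ according to the chamber containing $\theta(t)$. On each of the resulting spectral subspaces, apply Proposition 6.1 with $v$ in that chamber.

On $\mathcal D_u$ we have $\theta(\chi)=u\theta(t)$. So $u$ is outgoing exactly when $\theta(\chi)\in\mathfrak a_{\Omega_u}^+$. Summing over the classes of $\sim$ gives the isomorphism (b) on $J$-invariants.

The norm of $\iota_\Omega$ on $\mathcal D_\Omega$ is at most $|W|^{1/2}$, since $\mathcal D_\Omega$ is a sum of at most $|W|$ spaces $\mathcal D_u$. Using (b) for $X_\Theta$ and transitivity, we get $\|\iota_\Theta\|^2\le2^{|\Delta|}|W|$ on $\mathcal L_\Theta$. This bound does not depend on $J$. So the maps glue to bounded $G$-maps, which proves (a) and (b). ∎

### 6.3 Proof of Theorem 2

We use two standard facts about the root system of $X$ (see [SV, §7.3] and [MW, I.1.8]).

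- The cones $w^{-1}\mathfrak a_\Omega^+$, for $w\in\bigsqcup_\Omega W_X(\Omega,\Theta)$, are disjoint, and their closures cover $\mathfrak a_\Theta$.
- Each such $w$ is a product of *elementary* elements. The elementary element attached to $\Xi=\Theta\sqcup\{\gamma\}$ is the unique $w\ne1$ in the Weyl group $W_\Xi$ with $w\Theta\subset\Xi$.

**Corank one.** Fix such a $\Xi$ and $w$, and work on $X_\Xi$. Let $u$ be a channel with $\Omega_u\subset\Xi$. For $v\in\Lambda_\Xi$, consider the unitary operator $U(v)^{-1}\circ v(\varpi)$ on $\mathcal K^\Xi$. It is the identity on $\mathcal K_1^\Xi$. On $\mathcal K_u^\Xi$ it equals $U(u^{-1}v-v)$, which has no nonzero fixed vector if $uv\ne v$.

So $\mathcal K_1^\Xi\perp\mathcal K_u^\Xi$ unless $u$ fixes $\mathfrak a_\Xi$ pointwise. The pointwise stabilizer of $\mathfrak a_\Xi$ in $W_X$ is $W_\Xi$. By (R), the only exceptions are therefore $u=1$ and $u=w$.

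Apply Proposition 6.1 on $X_\Xi$, with a generic $v$ for which $w$ is outgoing and $1$ is not. It gives $\mathcal K_1^\Xi\subset\mathcal K_w^\Xi$. By symmetry the two spaces are equal. Applying $\iota_\Xi$ gives $\mathcal K_1=\mathcal K_w$.

**General channels.** The fundamental domain was arbitrary, so we may iterate. Thus $\mathcal K_w=\mathcal K_1$ for every $w\in W_X(\Omega,\Theta)$.

For any other channel $u$, the open cone $u^{-1}\mathfrak a_{\Omega_u}^+$ meets one of the cones $w^{-1}\mathfrak a_\Omega^+$. Proposition 6.1 then gives $\mathcal K_u\perp\mathcal K_w=\mathcal K_1$.

**The operators on discrete spectra.** On $\mathcal D_1$, define $S_w=(\iota_\Omega|_{\mathcal D_w})^{-1}\iota_\Theta$. Do the same with each translate of $E$ in place of $E$. This gives a unitary $\mathcal H_J$-linear map $S_w:\mathcal D_\Theta\to\mathcal D_\Omega$.

It has the stated equivariance because it commutes with functions of $t(z)$. By construction $\iota_\Omega S_w=\iota_\Theta$. By the previous paragraph, $\iota_\Omega^*\iota_\Theta=\sum_wS_w$ between discrete spectra.

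Equivariance and the identity $\iota_\Omega S_w=\iota_\Theta$ determine $S_w$, since $\iota_\Omega$ is injective on $\mathcal D_w$. This gives $S_{w'}S_w=S_{w'w}$, and independence of $E$ and $J$.

Let $T=\sum_\Theta c(\Theta)^{-1/2}\iota_{\Theta,\rm disc}$. These identities say that $T^*T$ is the orthogonal projection onto the vectors with $S_wf_\Theta=f_\Omega$. The map $T$ has dense image. So $T^*$ is an isometry onto that subspace.

**Extension to the whole spectrum.** Condition (R) passes to each $X_\Theta$. By uniqueness and transitivity, the scattering operators of $X_\Theta$ are among those of $X$. For $\Upsilon\subset\Theta$ and $g\in\mathcal D_\Upsilon$, set
$$S_w\,\iota_\Upsilon^\Theta g=\iota_{w\Upsilon}^\Omega S_wg.$$
This preserves inner products, by the formulas for $\iota^*\iota$ on $X_\Theta$ and $X_\Omega$, the composition law, and $wW_\Theta w^{-1}=W_\Omega$. So it extends to a unitary map $L^2(X_\Theta)\to L^2(X_\Omega)$. The equivariance and the first two identities of the theorem hold on these spanning vectors, hence everywhere. ∎

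**Remark.** The proof uses (R) only for subsets associate to $\Theta$. For $\Theta=\emptyset$ it holds automatically, because an isometry of $\mathfrak a_X$ fixing $\gamma^\perp$ pointwise is $1$ or the reflection in $\gamma$. So the scattering theorem for the most continuous part of the spectrum holds for every standard $X$.
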